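# The isospectral set of the harmonic oscillator is path connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the potentials on the real line with a given discrete spectrum, bounded below, form a path connected set. This holds in $L^p_{\rm loc}$, $C^r$ and $C^\infty$, with no condition at infinity, and answers a question of Gesztesy and Simon. We also determine which sequences occur as spectra.

## 1. Results

For real $V\in L^1_{\rm loc}(\mathbb R)$ let $H_V=-d^2/dx^2+V$. If $H_V$ is bounded below, it is in the limit point case at both ends. Fix a sequence $\Lambda=\{\lambda_0<\lambda_1<\cdots\}$ with $\lambda_n\to\infty$. Let $X$ be $L^p_{\rm loc}(\mathbb R)$ with $1\le p<\infty$, or $C^r(\mathbb R)$ with $0\le r\le\infty$, with the topology of convergence on compact intervals. Put
$$\mathcal M_X(\Lambda)=\{V\in X:\ H_V\text{ is bounded below and has spectrum }\Lambda\}.$$
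As formulated in [CK], the inverse problem has two parts: characterize the spectra, and describe the isospectral sets.

**Previous results.** McKean and Trubowitz [MT] and Levitan [L] described the rapidly decaying isospectral perturbations of $x^2$. Chelkak, Kargaev and Korotyaev [CKK] solved both parts for $V=x^2+q$ with $q',xq\in L^2$. Chelkak and Korotyaev [CK] did so on the half-line.

Gesztesy and Simon [GS] proved that on the *half-line* every isospectral set is connected, because its spectral measures form a convex set. This convexity fails on the line. They asked whether $\mathcal M_X(\{1,3,5,\dots\})$ is connected for $X=L^1_{\rm loc}$, $C^r$ or $C^\infty$, and noted that this is open for classes large enough to contain the translates of $x^2$. They also suggested that general isospectral sets might have two components, separating for example $\log(1+|x|)+e^x$ from its mirror image. I know of no later resolution of these questions.

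**Theorem A.** *For every $\Lambda$ and $X$, any two points of $\mathcal M_X(\Lambda)$ are joined by a continuous path in $\mathcal M_X(\Lambda)$. The interior of the path can be chosen to be a continuous path in $C^\infty$.*

**Theorem B.** *$\mathcal M_X(\Lambda)$ is nonempty if and only if $\sqrt{\lambda_{n+1}}-\sqrt{\lambda_n}\to0$.*

Thus the question about the oscillator has a positive answer, and a second component never occurs. The necessity in Theorem B is classical in substance; the point is sufficiency. For example, the primes are the spectrum of a Schrödinger operator on the line if and only if $p_{n+1}-p_n=o(\sqrt{p_n})$.

**Plan.** Section 3 constructs a model potential whose eigenfunctions have well-distributed phases. Section 4 joins it to any isospectral potential by a path that is continuous in a weaker topology. Sections 5–8 correct this path by an implicit function argument.

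The main obstacle is that the linearized problem degenerates: at $V=x^2$ every first-order isospectral variation is odd. Section 7 removes this degeneracy by a small oscillating change of the norming constants.

## 2. Preliminaries

Write $\langle k\rangle=1+|k|$ and
$$\hat e(x)=\int e^{-ikx}de(k),\qquad \mathcal Ce(z)=\int\frac{de(k)}{k-z}=i\int_0^\infty\hat e(x)e^{izx}dx .$$
The *band* of $e$ is $\operatorname{supp}\hat e$. We write $e\sim_Le'$ if $\hat e=\hat e'$ on $(-L,L)$. Fix a real even $\chi$ with $\hat\chi\in C_c^\infty$ and $\hat\chi=1$ on $[-1,1]$, and put $\chi_R=R\chi(R\,\cdot)$. The traceless part of a matrix $A$ is $A^\circ$.

Put $k_{\pm n}=\pm\sqrt{\lambda_n-\lambda_0}$, $K=\{k_n\}_{n\in\mathbb Z}$ and $\Delta_j=[j-\frac12,j+\frac12]$. For a measure $e$ let $[e]_j=|e|(\Delta_j)$. For a sequence $y=(y_n)$ let $[y]_j$ and $y_j^*$ be its $\ell^2$ and $\ell^\infty$ norms over $\{n:k_n\in\Delta_j\}$.

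### 2.1. Reduction to a Dirac system

For real $a\in L^2_{\rm loc}(\mathbb R)$ consider
$$\phi'=(a\sigma+zJ)\phi,\qquad \sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
This is the eigenvalue equation of a self-adjoint Dirac operator. Let $\mathcal D\subset L^2_{\rm loc}$ consist of those $a$ for which its spectrum is $K$ and $\exp\int_0^xa\in L^2(\mathbb R)$.

Let $X'$ be $W^{1,p}_{\rm loc}$ or $C^{r+1}$, according to $X$. The square of the Dirac operator is $H_{a^2+a'}\oplus H_{a^2-a'}$, and the two summands have the same nonzero spectrum. Hence $a\mapsto\lambda_0+a^2+a'$ maps $\mathcal D\cap X'$ continuously into $\mathcal M_X(\Lambda)$. It is onto: take for $a$ the logarithmic derivative of the ground state. We may therefore work in $\mathcal D$.

For $a\in\mathcal D$ let $\phi_n(x)$ be real normalized eigenfunctions with $\phi_{-n}=\sigma\phi_n$. We abbreviate $\phi_n=\phi_n(0)=(u_n,v_n)^T$.

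Convergence in $L^2_{\rm loc}$ implies strong resolvent convergence. So along a path in $\mathcal D$ the eigenfunctions can be chosen continuous, both in $L^2$ and locally uniformly. Together with Fatou's lemma, strong resolvent convergence also gives:

**(C)** If $a^j\in\mathcal D$, $a^j\to a$ in $L^2_{\rm loc}$, and each $\phi_n^j$ has a nonzero limit, then $a\in\mathcal D$.

### 2.2. Weyl functions

For any $a$, let $W_\pm=(1,\pm m_\pm)^T$ be the initial values of the solutions that are square integrable at $\pm\infty$. The $m_\pm$ are odd Herglotz functions, with measures $\rho_\pm$. The function $m_-$ is the $m_+$ of $-a(-x)$. Put
$$M=\frac{m_++m_-}2,\qquad \mathbf M=-\frac{W_+W_-^T+W_-W_+^T}{4M}.$$
Then $\mathbf M$ is the mean of the values $G_z(0,0\pm)$ of the Green function. For $a\in\mathcal D$ its measure is $\mathbf N=\sum\phi_n\phi_n^T\delta_{k_n}$.

Write $a=\Psi\cdot b$ if $\det\Psi(z)=1$ and $W^a_\pm$ is proportional to $\Psi W_\pm^b$. Then $\mathbf M^a=\Psi\mathbf M^b\Psi^T$. In particular, for $a,b\in\mathcal D$ we have $\phi_n^a=\pm\Psi(k_n)\phi_n^b$ whenever $\Psi$ is holomorphic at $k_n$. Any two potentials are related by
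$$\Psi_{b\to a}=Q^{-1/2}\begin{pmatrix}1&0\\ m_+^a-Qm_+^b&Q\end{pmatrix},\qquad Q=M^a/M^b .$$
All our matrices satisfy $\Psi(\bar z)=\overline{\Psi(z)}$ and $\Psi(-z)=\sigma\Psi(z)\sigma$. Correspondingly, a real matrix measure is called *symmetric* if $e(-k)=-\sigma e(k)\sigma$.

### 2.3. Kernels

The analytic functions on $\mathbb C_+$ used below are Fourier–Laplace transforms of tempered distributions on $[0,\infty)$, called their *kernels*. Write $F\equiv_LG$ if the kernels agree for $x<L$. This relation respects products.

For $1<q\le2$, let $\mathcal A^q$ consist of the $F$ such that, for every $L$,
$$F\equiv_Lc+F_L,\qquad F_L(z)=\int_0^L\kappa(x)e^{izx}dx\in L^q(\mathbb R).$$
The seminorms are $|c|+\|F_L\|_q$. For $q=2$ the condition means $\kappa\in L^2_{\rm loc}$. It holds for every $q$ if $\kappa\in W^{1,1}_{\rm loc}$.

Volterra convolutions are quasinilpotent. Hence functions analytic near $c$ act continuously on $\mathcal A^q$, and likewise on functions with $\kappa\in X'[0,L]$.

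We use the following form of Krein's inverse theorem.

**Theorem K.** *The measures $\rho_+$ of real potentials $a\in L^2_{\rm loc}[0,\infty)$ are exactly the even positive tempered measures with $\hat\rho_+=2\delta+\kappa$, where $\kappa\in L^2_{\rm loc}$ and $1+\frac12\kappa*$ is strictly positive on every $L^2(0,r)$. One has $m_+=i+i\int_0^\infty\kappa e^{izx}dx$ and*
$$a(r/2)=\Gamma_r(r),\qquad \Gamma_r(x)+\tfrac12\int_0^r\kappa(x-x')\Gamma_r(x')dx'=\kappa(x).\tag{1}$$
*The correspondence $a|_{[0,L/2]}\leftrightarrow\kappa|_{[0,L]}$ is a homeomorphism in $L^2$ and in $X'$.*

For $L^2$ see [D], [P]. The $X'$ statement is the usual smoothness theorem of Gelfand–Levitan theory; compare [GS, Theorem 2]. It follows by differentiating (1) after rescaling to $[0,1]$ and, in the other direction, by differentiating the Volterra equations for the transformation kernels.

By M. Riesz's theorem, membership and convergence of $m_\pm$ in $\mathcal A^q$ are equivalent to those of all $\chi_R*(\rho_\pm-dk/\pi)$ in $L^q$.

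**Lemma 1.**

*(a) For each $\delta>0$, $m_\pm\to i$ as $z\to\infty$ in $\Im z\ge\delta$. If Weyl functions $m^j$ converge to $m$ in $\mathcal A^q$, then $\sup_{\Im z\ge\delta}(\Im z)^{1/q}|m^j-m|\to0$.*

*(b) The translates of $\rho_\pm$ and $\mathbf N$ converge vaguely at infinity to $dk/\pi$ and $I\,dk/2\pi$, uniformly on compact sets of potentials. In particular, $\sup_j[\phi]_j$ is bounded on compact subsets of $\mathcal D$.*

*(c) If $a\in\mathcal D$, then $\sum|G(k_n)\phi_n|^2\ge c_R\|G\|_2^2$ for matrix functions $G\in L^2$ with band in $[-R,R]$.*

*Proof.* Let $f=(i-m)/(i+m)$, so $|f|\le1$. The bounded analytic function $e^{-iLz}(f-f_L)$ has boundary modulus at most $1+o(1)$ at infinity. Thus $\limsup|f|\le e^{-L\delta}$ at infinity in $\Im z\ge\delta$. Similarly,
$$|f^j-f|\le o(1)(\Im z)^{-1/q}+(2+o(1))e^{-L\Im z}.$$
Since $L$ is arbitrary, (a) follows, and (a) implies (b).

Since $\hat{\mathbf N}\in I\delta+L^2_{\rm loc}$, the form in (c) is a positive multiple of the identity plus a compact form. A null vector $G$ would give infinitely many independent null vectors $e^{ixk}G$, $|x|<1$, for the band $[-R-1,R+1]$. This is impossible. ∎

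Part (b) proves the necessity in Theorem B. The proof of (c) also shows that strict positivity in Theorem K is automatic.

**Lemma 2.** *Let $b\in X'$ and $a=\Psi\cdot b$, where $\Psi\in\mathcal A^2$ has constant term $I$. Suppose $\Psi^\circ\equiv_L\mathcal Cn$, with $n$ real and $\hat n\in X'(-L,L)$. Then $a\in X'(-L/2,L/2)$. On that interval $a$ depends continuously on $(b,\hat n)$, and it equals $b$ if $\hat n=0$.*

*Proof.* We have $\Psi\equiv_L\sqrt{1-\det\mathcal Cn}\,I+\mathcal Cn$. So Theorem K gives the assertions on each side of $0$. It remains to match the one-sided jets.

Integration by parts identifies the jet of a kernel at $0$ with a truncated series in $1/z$. The series of $m_+$ and $-m_-$ are the formal solutions of
$$m'=-2am-z(1+m^2)$$
with leading terms $i$ and $-i$. The coefficient of $z^{-j-1}$ is a nonzero multiple of $a^{(j)}(0\pm)$ plus a polynomial in lower derivatives. Hence the jets match exactly when the two series are complex conjugate, coefficient by coefficient.

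This holds for $b$. Since $\hat n(-x)=\overline{\hat n(x)}$ and $\hat n$ is regular across $0$, the series of $\mathcal Cn$ is real, and therefore so is that of $\Psi$. Hence it holds for $a$. ∎

## 3. A model potential, and the proof of Theorem B

From now on assume $k_{n+1}-k_n\to0$. Put $\omega_n=(u_n-iv_n)/(u_n+iv_n)$. Call $a\in\mathcal D$ *mixing* if the translates of $\sum|\phi_n|^2\omega_n^2\delta_{k_n}$ tend vaguely to $0$ at infinity. Translating $a$ preserves this property, because the transfer matrix over $[0,x]$ is $e^{kxJ}+o(1)$.

For a real traceless matrix function $A$ put
$$D(A,\phi)^2=\sum_n\frac{(\phi_n^TJA(k_n)\phi_n)^2}{|\phi_n|^2}.$$
Each summand is $|\phi_n|^2$ times a trigonometric polynomial of degree two in $\omega_n$. So for mixing $a$ and continuous, rapidly decreasing $A$, Lemma 1(b) gives
$$\lim_{j\to\infty}D(A(\cdot-j),\phi)^2=\frac1\pi\int\operatorname*{mean}_{|\xi|=1}(\xi^TJA(k)\xi)^2\,dk\asymp\int|A|^2 .\tag{2}$$

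**Proposition 3.** *There is a mixing $a^0\in\mathcal D\cap C^\infty$.*

*Proof.* Let $I_n$ be the set of points whose nearest point of $K$ is $k_n$, and put $d(t)=|I_n|$ on $I_n$. Let $\theta$ be a small absolute constant, and put
$$Y=\max(1,\sup d/\theta),\qquad z_j=(j+i)(|j|+Y),\quad j\in\mathbb Z.$$
Let $j(t)$ be the index of the $\Re z_j$ nearest to $t$.

Choose an even sequence $\Omega_j\ge1/Y$ with $\Omega_j\le\langle j-l\rangle^{1/4}\Omega_l$. Let it tend to infinity so slowly that $\Omega_{j(t)}d(t)$ is at most $\theta$ and tends to $0$. Let $g$ be the Blaschke product with $g(0)=1$ and zeros $z_j$ of multiplicity $\lceil\Omega_j\Im z_j\rceil$. Write $g^2=e^{i\Phi}$ on $\mathbb R$.

Since $|\Re(z_j-z_l)|\ge\frac12|j-l|\Im z_j$, summing Poisson kernels gives
$$\Phi'(t)\asymp\Omega_{j(t)},\qquad|\Phi''|\le\Phi'/Y\le C\Phi'^2,\qquad \frac{\Phi'(s)}{\Phi'(t)}\le C\langle\Phi'(s)(t-s)\rangle^{1/4}.$$
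The nearest zero alone gives $|g(t+i\log\langle t\rangle)|\le\langle t\rangle^{-c\Omega_{j(t)}}$. Shifting the contour to this curve shows that every $F\in gH^\infty$ has a $C^\infty$ kernel, flat at $0$.

Define
$$\mathcal K(t,s)=\frac{\sin(2\Delta)\sin\Delta}{\pi\Phi'(t)(t-s)^2},\qquad\Delta=\Phi(t)-\Phi(s).$$
The space $E_l=\bar g^{2l}H^2\cap g^{2l}\overline{H^2}$ has reproducing kernel $\sin(l\Delta)/\pi(t-s)$. For $F\in E_1$, the function $F(s)\sin\Delta/(t-s)$ belongs to $E_2$. Hence $\int\mathcal K(t,s)F(s)ds=F(t)$.

The estimates on $\Phi$ give $|\partial_t\mathcal K|\le C(|t-s|+1/\Phi'(s))^{-2}$. So $\int d(t)|\partial_t\mathcal K(t,s)|dt$ is at most $C\theta$ and tends to $0$ as $|s|\to\infty$. Therefore the operator
$$(\mathcal Ru)(s)=\sum_n\int_{I_n}\big(\mathcal K(k_n,s)-\mathcal K(t,s)\big)u(t)\,dt$$
has norm at most $1/3$ on $L^\infty$. The solution of $u+\mathcal Ru=1$ is even, is at least $1/2$, and tends to $1$ at infinity. The positive weights $\nu_n=\pi^{-1}\int_{I_n}u$ satisfy
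$$\sum\nu_nF(k_n)=\pi^{-1}\int F\qquad(F\in E_1\cap L^1).$$

Apply this to $F(k)=z/(k^2-z^2)$ and its $z$-derivatives at the zeros of $g^2$. It shows that the odd Herglotz function $P(z)=\sum\nu_nz/(k_n^2-z^2)$ equals $i$ at these zeros, with multiplicity. So $g^2$ divides the inner function $\Theta=(P-i)/(P+i)$.

Put $f_-=g$, $f_+=\Theta/g$ and $m_\pm=i(1-f_\pm)/(1+f_\pm)$. Both $f_\pm$ lie in $gH^\infty$. By Theorem K, the $m_\pm$ are the Weyl functions of a smooth potential $a^0$, flat at $0$. Since $\operatorname{tr}\mathbf M=P$, its spectrum is $K$. Since $m_\pm(0)=0$, it belongs to $\mathcal D$.

Finally, $|\phi_n|^2=\nu_n\sim|I_n|/\pi$ and $\omega_n^2=e^{i\Phi(k_n)}$. As $\Phi'd\to0$, the measure in the definition of mixing may be replaced by $e^{i\Phi}dk/\pi$. Its translates tend to zero by integration by parts. ∎

This proves Theorem B.

## 4. A path in a weaker topology

Fix $q=16/15$ and two potentials in $\mathcal D\cap X'$ that we wish to join. Choose the origin so that, for both of them and for $a^0$, the potential is differentiable at $0$ and no $u_n$ vanishes. Almost every point will do. Let $b$ denote either of the two given potentials.

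For these three potentials, $M$ has simple zeros on $K$ and simple poles $\pm\mu_n$, where $\mu_n\in(k_{n-1},k_n)$ for $n\ge1$. Each $\mu_n$ is a pole of exactly one of $m_\pm$. Record which one by a sign $\varsigma_n$, and call $(\mu_n,\varsigma_n)_{n\geq1}$ the *divisor*. Both signs occur infinitely often.

Let $\xi=\pi^{-1}\arg M(k+i0)$. We claim that $\int_0^k(\xi-\frac12)$ converges as $k\to\infty$. By (1), the kernel of $M/i-1$ is
$$\tfrac12\big(a(x/2)-a(-x/2)\big)+O(x)=O(x).$$
So the kernel of $\log(M/i)$ is also $O(x)$. Thus the Fourier transform of the Lipschitz function $\int_0^k(\xi-\frac12)$ lies in $\mathbb C\delta+L^1_{\rm loc}$. The convolutions of this function with $\chi_R$ have limits at infinity and approximate it uniformly, which proves the claim. Consequently,
$$\sum_n(\mu_n^b-\mu_n^0)\quad\text{converges.}\tag{3}$$

**Finite changes.** Changing finitely many entries of a divisor multiplies $M$ by factors $(z^2-\mu_n^2)/(z^2-\tilde\mu_n^2)$. The result is again Herglotz, by interlacing. Distribute the atoms of $2M$ between $\rho_\pm$ according to the signs. The $\rho_\pm$ then change by finite measures, so Theorem K gives a point of $\mathcal D$ with $m_\pm\in\mathcal A^q$.

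Two moves are continuous in $\mathcal A^q$.

* Slide one $\mu_n$ inside its gap.
* Exchange two adjacent opposite signs. To do this, move $\mu_n,\mu_{n+1}$ to $k_n\mp\alpha$, let $\alpha\downarrow0$, exchange the signs, and return.

In the second move the two atoms have the same positive limit. At $\alpha=0$ both $m_\pm$ have a pole at $k_n$, so $k_n$ remains an eigenvalue. In both moves the measures vary weakly continuously, with relative change $O(k^{-2})$ at infinity. This gives the asserted continuity.

An *$N$-hybrid* of divisors $\mathbf d^0,\mathbf d^1$ agrees with $\mathbf d^1$ for $n\le N$ and with $\mathbf d^0$ for $n>N$, apart from at most five exceptional indices $n>N$. Collisions of the kind just described are allowed at exceptional indices.

**Lemma 4.** *Suppose $\mathbf d^0,\mathbf d^1$ have Weyl functions in $\mathcal A^q$ and $\sum(\mu_n^1-\mu_n^0)$ converges. Then the Weyl functions of any sequence of $N$-hybrids converge to $m_\pm^1$ in $\mathcal A^q$ as $N\to\infty$.*

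*Proof.* Put $T=k_N$ and $Z(k)=-\int_k^\infty(\xi^1-\xi^0)$, so that $Z\to0$. Let $M^N$ belong to the hybrid without exceptions. The exponential Herglotz representation and the normalization at $i\infty$ give
$$\log\frac{M^N}{M^0}=\int_0^T\frac{2k\,dZ(k)}{k^2-z^2},\qquad\log\frac{M^1}{M^N}=\int_T^\infty\frac{2k\,dZ(k)}{k^2-z^2}.$$
Integrate by parts. The second integral is $o(1)/\Im z$ on $\mathbb C_+$, and $o(1)/(T-|z|)$ for real $|z|<T$. The first is $o(1)/(|z|-T)$ for real $|z|>T$, as one sees by splitting at $\sqrt T$.

Let $E$ consist of $\pm T$ and the points $\pm k_n$ with $n$ exceptional. Put
$$\rho_\pm^{\rm cut}=1_{|k|<T}\rho_\pm^1+1_{|k|>T}\rho_\pm^0 .$$
Fix $\delta>0$. At distance at least $\delta$ from $E$, the exceptional factors are $1+o(1)/\operatorname{dist}(z,E)$, because the gaps tend to zero. So at such real points
$$\rho_\pm=\big(1+o(1)/\operatorname{dist}(k,E)\big)\rho_\pm^{\rm cut}.$$
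For $k\in E$ we have $M(k+i\delta)\to i$. Hence both measures give the $\delta$-neighbourhood of $E$ mass at most $C\delta+o(1)$. It follows that $\|[\rho_\pm-\rho_\pm^{\rm cut}]\|_{\ell^q}\to0$.

It remains to treat $\rho_\pm^{\rm cut}-\rho_\pm^1=1_{|k|>T}\tau$, where $\tau=\rho^0_\pm-\rho^1_\pm$. By Lemma 1(b), replacing the indicator by $\chi_R*1_{|k|>T}$ costs at most $C/R+o(1)$ in total variation. After this replacement, the convolution with a fixed $\chi_L$ is unchanged if $\tau$ is replaced by $\chi_{R'}*\tau\in L^q$, for $R'$ large. Dominated convergence finishes the proof. ∎

**The path.** Let $\mathbf e^N$ be the $N$-hybrid of $a^0$ and $b$ without exceptions. We join $\mathbf e^N$ to $\mathbf e=\mathbf e^{N+1}$.

First slide $\mu_{N+1}$ into place. If its sign is wrong, let $N+1=n_1<n_2<\cdots$ be the indices $\ge N+1$ at which $\mathbf e$ has the same sign as at $N+1$. Let $\mathbf e_j$ be $\mathbf e$ with the sign at $n_j$ reversed. We are now at $\mathbf e_1$.

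Adjacent exchanges take $\mathbf e_j$ to $\mathbf e_{j+1}$. Throughout these exchanges the divisor differs from $\mathbf e$ at no more than four indices, all at least $n_j$. By Lemma 4 for the pair $(\mathbf e,\mathbf e)$, the infinite concatenation converges to $\mathbf e$.

Use the parameter interval $[N,N+1]$ for this stage, which consists of $N$-hybrids. By (3) and Lemma 4 we obtain a path $a_s\in\mathcal D$, $0\le s<\infty$, starting at $a^0$. Its Weyl functions are continuous in $\mathcal A^q$ and converge to those of $b$.

Let $T=T(s)$ interpolate $T(N)=k_N$ linearly, and put $\Psi^s=\Psi_{b\to a_s}$.

**Lemma 5.**

*(a) As $s\to\infty$, $\Psi^s\to I$ in $\mathcal A^q$ and uniformly on $|\Im z|=1$. For fixed $\delta>0$,*
$$|\Psi^s(z)-I|\le o(1)\langle T-|\Re z|\rangle^{-1/q}\qquad(|\Re z|\le T-\delta,\ |\Im z|\le1).$$

*(b) Suppose $x_i\to\infty$ and $x_i\ge T(s_i)$. Then the measures $\sum|\phi_n|^2\omega_n^2\delta_{k_n-x_i}$ of $a_{s_i}$ tend vaguely to zero on $(0,\infty)$. In particular, the path is mixing locally uniformly in $s$.*

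*Proof.* (a) The matrix $\Psi^s$ is holomorphic across $(-k_N,k_N)$, since the zeros, poles and signs agree there. Lemma 1(a) gives $|\Psi^s-I|\le o(1)|\Im z|^{-1/q}$ outside any fixed horizontal strip around $\mathbb R$. Inside the strip, the Herglotz property bounds $\Psi^s$ by a fixed power of $1/|\Im z|$. Apply the sub-mean inequality to $\log|\Psi^s-I|$ on the circle about $z$ of radius $(k_N-|\Re z|)/2$.

(b) By Lemma 1(a), $\Psi_{a^0\to a_{s_i}}(x_i+z)\to I$ off the real axis. For $\Re z>0$ it is holomorphic except in at most five shrinking real intervals. Pass to a subsequence. The argument for (a) then gives convergence near every positive real point, with at most five exceptions. Near these points of convergence, $\phi_n=\pm(I+o(1))\phi_n^0$. By Lemma 1(b), no mass concentrates at the exceptions. Now use that $a^0$ is mixing. ∎

## 5. Changing the norming constants

We use the Gelfand–Levitan, or double commutation, transformation; compare [MT]. Put
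$$S_{nl}(x)=\int\operatorname{sgn}(x-x')\,\phi_n(x')^T\phi_l(x')\,dx' .$$
This is a unitary involution on $\ell^2$, and it acts componentwise on vector sequences. Green's identity gives $(k_n-k_l)S_{nl}=2\phi_n^TJ\phi_l$. Use unitarity for neighbouring windows $\Delta_j$ and this identity for the others. At $x=0$ this yields
$$[S\xi]_j\le C\sum_l\frac{[\xi]_l}{\langle j-l\rangle},\tag{4}$$
where $C$ depends only on $\sup_j[\phi]_j$.

**Lemma 6.** *Let $a\in\mathcal D$, and let $h$ be a real even sequence with $|h_n|\le\frac12$ and $h^*\in\ell^2$. Define*
$$p=\phi-S(1+hS)^{-1}h\phi,\qquad\tau(h)=-2\sum h_np_n\phi_n^TJ\,\delta_{k_n},\qquad\Psi_h=I+\mathcal C\tau(h).$$
*Thus $p=\phi-Shp$. Then $\Psi_h\cdot a$ exists and belongs to $\mathcal D$, and its eigenvectors at $0$ are $\tilde\phi_n=\sqrt{1-h_n^2}\,p_n$.*

*Proof.* First let $h$ have finite support, and define $p$ and $\Psi_h$ at every $x$ by the same formulas. By the symmetry $n\mapsto-n$, the matrix $B=\sum h_np_n\phi_n^T$ is diagonal. Differentiate $(1+Sh)p=\phi$, using $S_{nl}'=2\phi_n^T\phi_l$ and Green's identity. This gives
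$$p_n'=(\tilde a\sigma+k_nJ)p_n,\qquad\tilde a\sigma=a\sigma-2(B+JBJ).$$
The same calculation shows that $\Psi_h(x,z)$ takes solutions for $a$ to solutions for $\tilde a$.

Also $(S(1+hS)^{-1})_{nn}'=2|p_n|^2$, and $S(x)\to\pm1$ strongly as $x\to\pm\infty$. Hence $\int|p_n|^2=(1-h_n^2)^{-1}$. So $\Psi_h$ preserves Weyl solutions. Its determinant is constant in $x$ and tends to $1$ along a sequence $x\to\infty$. The new Weyl matrix $\Psi_h\mathbf M\Psi_h^T$ is holomorphic off $K$, so $\tilde a\in\mathcal D$.

For general $h$, truncate. By Gronwall's inequality, $|\phi_n(x)|\le C|\phi_n|$ locally uniformly in $x$. So the $p_n(x)$ converge, and the identity for their norms persists. The measures $\tau$ converge in the norm $\|[\cdot]\|_{\ell^2}$, so $\Psi_h$ converges in $\mathcal A^2$. Apply Theorem K and (C). ∎

If $a$ and $h$ vary continuously, so does the new potential, and $\tilde\phi-\phi$ is continuous in $\ell^2$. In particular, the transformation preserves locally uniform mixing.

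## 6. A correction theorem

We use two regimes: $q=16/15$ with arbitrary $T\ge0$, and $q=2$ with $T=0$. Put
$$w_j=\langle(T-|j|)_+\rangle^{-2/3},\qquad\|\beta\|_{(0)}=\|\beta\|_{\ell^4(|j|<T)}+\|\beta\|_{\ell^q(|j|\ge T)},$$
and $\|e\|_{(i)}=\|[e]/w^i\|_{(0)}$ for $i=1,2$.

We have $w_j\le\langle j-l\rangle^{2/3}w_l$, and convolution with $\langle\cdot\rangle^{-3}$ is bounded in $\|\cdot\|_{(0)}$. Hölder's inequality gives
$$\sum_l\frac{[e]_l}{\langle j-l\rangle}\le C\|e\|_{(1)}w_j .\tag{5}$$
All constants are independent of $T$.

Given $R\ge L$, define $e\star e'$ by
$$\mathcal C(e\star e')=\mathcal C(\chi_R*e)\,\mathcal C(\chi_R*e').$$
Then $\mathcal Ce\,\mathcal Ce'\equiv_L\mathcal C(e\star e')$. Taking imaginary parts on $\mathbb R$ and using (5) gives
$$\|e\star e'\|_{(2)}\le C_R\|e\|_{(1)}\|e'\|_{(1)} .\tag{6}$$

Fix a real even Schwartz function $\zeta$ with band in $[-1,1]$, $\zeta(0)=1$, and $\zeta\ge\frac12$ on $[-1,1]$. For a large absolute constant $C_1$, let $\mathcal T_L$ be the set of real traceless matrix functions $A$ with band in $[-L-1,L+1]$ and
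$$|A(k)|\le C_1\langle k\rangle^{-10},\qquad\max_{|k|\le1}|A(k)|\ge\tfrac12 .$$
This set is compact in the norm $\sup\langle k\rangle^9|A|$. For $0<\gamma\le1$, our nondegeneracy condition is
$$D(A(\cdot-j),\phi)\ge\gamma w_j\qquad(A\in\mathcal T_L,\ j\in\mathbb Z,\ |j|\ge T_0).\tag{F}$$

The linearization of $\tau(y)$ is $\mathcal Ly=-2\sum y_n\phi_n\phi_n^TJ\delta_{k_n}$. Put
$$|y|_\gamma=\gamma\|y\phi\|_{(1)}+\gamma^2\|y^*\|_{(0)}.$$

**Lemma 7.** *Assume (F), and let $e$ be symmetric and traceless. There are an even $y$ and a symmetric traceless $n'$, supported in $|k|\le T_0+1$, such that*
$$\mathcal Ly-n'\sim_Le,\qquad|y|_\gamma+\|n'\|_{(2)}\le C\|e\|_{(2)}.$$

*Proof.* We use duality and a good-interval argument as in [Ko]. Put $\beta=\langle\cdot\rangle^{-3}*([e]/w^2)$, so that $\beta_j\le\langle j-l\rangle^3\beta_l$. Consider the pairs $(y,n')$ with the stated support and
$$y_j^*\le C\beta_j/\gamma^2,\qquad[y\phi]_j\le Cw_j\beta_j/\gamma,\qquad[n']_j\le Cw_j^2\beta_j.$$
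They form a weakly compact convex set. By Hahn–Banach it suffices to show the following: for each real traceless $A$ with $\hat A\in C_c^\infty(-L,L)$, some such pair satisfies
$$\int\operatorname{tr}A\,d(\mathcal Ly-n')\ge\int\operatorname{tr}A\,de .$$

Let $A_j=\max_{\Delta_j}|A|$. Call $j$ a *peak* if $A_l\le\langle l-j\rangle^6A_j$ for all $l$. For any $l$, a maximizer $j$ of $A_j\langle l-j\rangle^{-6}$ is a peak, and it satisfies $A_l\le\langle l-j\rangle^{-6}A_j$. Hence
$$\Big|\int\operatorname{tr}A\,de\Big|\le C\sum_{\text{peaks}}w_j^2\beta_jA_j .$$

Peaks with $|j|<T_0$ are handled by point masses in $n'$. For every other peak, $\zeta A(\cdot+j)/A_j\in\mathcal T_L$, so
$$D_j:=D(\zeta(\cdot-j)A,\phi)\ge\gamma w_jA_j.$$
Summing over these peaks, take
$$y_n=-C\sum_j\frac{w_j^2\beta_jA_j}{D_j^2}\,\zeta(k_n-j)^2\,\frac{\phi_n^TJA(k_n)\phi_n}{|\phi_n|^2}.$$
The $j$th term contributes $2Cw_j^2\beta_jA_j$ to the pairing. Its contributions to $y_l^*$ and $[y\phi]_l$ are at most $C\langle l-j\rangle^{-10}$ times $\beta_j/\gamma^2$ and $w_j\beta_j/\gamma$, respectively. This proves the required bounds.

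Finally, average a solution with its reflection to obtain the symmetries. ∎

**Proposition 8.** *Let $a_s$ be a path in $\mathcal D$ satisfying (F). Here $T,T_0,\gamma,R$ are continuous in $s$, and $L\le R$ is integer valued and upper semicontinuous. Let $e_s,n_s$ be norm-continuous symmetric measures, with $n_s$ traceless, such that*
$$\|e_s\|_{(1)}\le\eta\gamma,\qquad\|e_s^\circ-n_s\|_{(2)}\le\eta\gamma^2 .$$
*Suppose the continuous function $\eta>0$ is sufficiently small in terms of $R$ and $\sup_j[\phi]_j$. Then there are continuous $y_s,n_s'$ such that*
$$\big(\Psi_{y_s}(I+\mathcal Ce_s)\big)^\circ\equiv_L\mathcal C(n_s+n_s'),\qquad|y_s|_\gamma+\|n_s'\|_{(2)}\le C\eta\gamma^2,$$
*and $n_s'$ is supported in $|k|\le T_0+2$.*

*Proof.* We must solve
$$\mathcal Ly+\mathcal N(y)+e^\circ-n-n'\sim_L0,\qquad\mathcal N(y)=\big(\tau(y)-\mathcal Ly+\tau(y)\star e\big)^\circ .$$

Work in a ball $|y|_\gamma\le C\eta\gamma^2$, and put $r=p-\phi=-S(y\phi+yr)$. By (4) and (5), the quantity $\|r\|=\sup_j[r]_j/w_j$ satisfies
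$$\|r\|\le C\|y\phi\|_{(1)}+C\|y^*\|_{(0)}\|r\|.$$
Thus $\|r\|\le C|y|_\gamma/\gamma$. Subtracting the equations for two sequences gives in the same way $\|r-\tilde r\|\le C|y-\tilde y|_\gamma/\gamma$. Since $\tau(y)-\mathcal Ly=-2\sum y_nr_n\phi_n^TJ\delta_{k_n}$, Cauchy–Schwarz on each $\Delta_j$ and (6) give
$$\|\mathcal N(y)-\mathcal N(\tilde y)\|_{(2)}\le C\eta|y-\tilde y|_\gamma .\tag{7}$$

We now run Graves's iteration [Gr] with a parameter, starting from $(y,n')=(0,0)$. Suppose the residual at step $i$ has a continuous representative $z_s$ with $\|z_s\|_{(2)}\le\varepsilon_i:=2^{-i}\eta\gamma^2$.

At each $s_0$, Lemma 7 supplies increments of size at most $C\varepsilon_i$ with
$$z':=z_{s_0}+\mathcal L_{s_0}\delta y-\delta n'\sim_{L(s_0)}0.$$
For $s$ near $s_0$ we have $L(s)\le L(s_0)$, the increments still have size at most $C\varepsilon_i$, and
$$\|z_s+\mathcal L_s\delta y-\delta n'-z'\|_{(2)}\le\varepsilon_i/4.$$
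Glue the increments and the measures $z'$ by a locally finite partition of unity. By (7), the new residual has a continuous representative of norm at most $\varepsilon_i/4+C\eta\varepsilon_i\le\varepsilon_{i+1}$. The increments are summable, locally uniformly in $s$. ∎

## 7. Removing the degeneracy

Return to $b$ and the path of Section 4. At frequencies above $T(s)$, condition (F) follows from mixing. Below $T(s)$ it may fail. The next lemma shows that a small oscillating rotation of the vectors $\phi_n^b$ restores it, provided the sign is chosen correctly in each window.

Put $j_L=j$ for even $L$ and $j_L=j+\frac12$ for odd $L$.

**Lemma 9.** *Given $L$ and $C_2$, there are $\theta>0$ and signs $c_j^L$ with the following property. Let $\psi$ be real, with band in $\{5L+7\le|x|\le5L+33\}$, and suppose*
$$0<c_j^L\psi(j_L)\le\theta,\qquad|\psi(k)|\le C_2|\psi(j_L)|\langle k-j\rangle.$$
*Then $D(A(\cdot-j),e^{\psi J}\phi^b)\ge\theta|\psi(j_L)|$ for every $A\in\mathcal T_L$.*

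*Proof.* Otherwise, for arbitrarily small $\theta$, both signs fail at some $j$. Let $(\psi_i,A_i)$, $i=1,2$, be counterexamples. Translate $j$ to $0$, and put $\varepsilon=\max_i|\psi_i(j_L)|\le\theta$.

Let $\tilde A_i=e^{-\psi_iJ}A_ie^{\psi_iJ}$. The failure means that
$$\tilde A_i(k_n)\phi_n^b=\alpha_{i,n}\phi_n^b+r_{i,n},$$
with bounded scalars $\alpha_{i,n}$ and $\|r_i\|_{\ell^2}\le\theta\varepsilon$. Therefore
$$[\tilde A_1,\tilde A_2]\phi^b=(\tilde A_1-\alpha_1)r_2-(\tilde A_2-\alpha_2)r_1$$
has norm $O(\theta\varepsilon)$. Expand in $\psi_i$ and apply Lemma 1(c), whose constant is unaffected by translation. We obtain
$$\Big\|[A_1,A_2]+\psi_1[[A_1,J],A_2]+\psi_2[A_1,[A_2,J]]\Big\|_2\le C\theta\varepsilon .$$
The first term has band in $|x|\le2L+2$, and the sum of the other two has band in $|x|\ge3L+5$. So the bound holds for these two parts separately.

Let $\theta\to0$ and pass to limits of $A_i$ and $\psi_i/\varepsilon$. The limits are entire functions. The limit of $(\psi_1-\psi_2)/\varepsilon$ is nonzero, because the signs at $j_L$ are opposite. Using the Jacobi identity, we get
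$$[A_1,A_2]=0,\qquad[[A_1,J],A_2]=0.$$

Nonzero commuting traceless $2\times2$ matrices are proportional. So $[A_1,J]$ is a real multiple of $A_1$ almost everywhere. It is also orthogonal to $A_1$ in the Frobenius product, so it vanishes. Thus $A_1=fJ$ for a nonzero scalar function $f$.

But $D(fJ,e^{\psi J}\phi^b)=\|f\phi^b\|_{\ell^2}$, which by Lemma 1(c) is bounded below uniformly under translations of $f$. This is a contradiction. ∎

**Proposition 10.** *There is a path in $\mathcal D$, parametrized by $[0,\infty)$ and starting at $a^0$, that is mixing locally uniformly and has the following property. On every compact interval it is continuous in $X'$ for large $s$, and it converges to $b$ in $X'$.*

*Proof.*

**Step 1: the rotation.** Put $v(k)=\langle T-|k|\rangle^{-2/3}$ and
$$\zeta_L(k)=\zeta(k)\frac{\sin2\pi k}{2\pi k}\cos((5L+20)k),$$
$$\psi^L(k)=\sum_{j\ge1}c_j^L\min\big(1,(j-\log T)_+\big)\,v(j)\,\big(\zeta_L(k-j_L)-\zeta_L(k+j_L)\big).$$
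For $\ell\ge1$, $L=\lfloor\ell\rfloor$ and small $t>0$, let
$$\psi=t\big((L+1-\ell)\psi^L+(\ell-L)\psi^{L+1}\big),\qquad R=20\ell+100.$$
Let $h$ be the even function whose Hilbert transform $\frac1\pi\,{\rm p.v.}\!\int h(u)(k-u)^{-1}du$ is $\psi$. Then
$$|\psi|+|h|+|h'|\le Ct\,v\iota,\qquad\iota(k)=\langle(\log T-|k|)_+\rangle^{-1}.$$
This bound does not depend on the signs. So the constants $C_2$ in Lemma 9 can be fixed before the signs are chosen.

In Steps 2–4, constants depend on $L$ but not on $t$ or $s$. The symbol $o(1)$ refers to $s\to\infty$, locally uniformly in $(\ell,t)$. Note that $\iota\le1$ and $\iota\to0$ locally uniformly.

We shall use the bound
$$\big\|v^{-1}\big(\langle\cdot\rangle^{-1}*vf\big)\big\|_4\le C\|f\|_2\tag{8}$$
and its discrete version. It follows from Young's inequality, $\|v\|_2\le C$, and
$$\frac{v(u)}{v(k)\langle u-k\rangle}\le C\big(\langle u-k\rangle^{-1}+v(u)v(k)^{1/2}\big).$$

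**Step 2: the error of the hybrid path.** Put $e_0=\chi_R*\pi^{-1}\Im\Psi^s(\cdot+i0)$. Then $\Psi^s\equiv_RI+\mathcal Ce_0$ and $\|e_0\|_q=o(1)$.

Write $e_0(k)$ as a contour integral of $(\Psi^s-I)\chi_R(k-z)$ over the boundary of $\{|\Im z|\le1,\ |\Re z|\ge T-1\}$. Lemma 5(a) then gives $|e_0(k)|\le o(1)\langle T-|k|\rangle^{-10}$ for $|k|\le T$. Hence
$$\|e_0\|_{(2)}=o(1),\qquad|\mathcal Ce_0(k+i0)|\le o(1)\langle(T-|k|)_+\rangle^{-1/q}.$$

Put $\mathfrak r=\chi_R*(\mathbf N^b-I\,dk/2\pi)\in L^2$, and define $\mathfrak r_s$ by
$$\tfrac i2I+\mathcal C\mathfrak r_s=(I+\mathcal Ce_0)(\tfrac i2I+\mathcal C\mathfrak r)(I+\mathcal Ce_0)^T.$$
The Weyl matrix of $a_s$ satisfies $\mathbf M\equiv_R\frac i2I+\mathcal C\mathfrak r_s$, and
$$\|\mathfrak r_s-\mathfrak r\|_2=o(1),\qquad|\mathfrak r_s-\mathfrak r|\le o(1)\langle(T-|k|)_+\rangle^{-1/q}.\tag{9}$$

**Step 3: the effect of $h$.** Apply Lemma 6 to $a_s$, with $h_n=h(k_n)$. Green's identity on the two half-lines gives
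$$\sum_l\frac{S_{nl}\phi_l}{k_l-z}=-\int\operatorname{sgn}(x)G_z(0,x)\phi_n(x)dx=\frac{2\mathbf M(z)J\phi_n}{z-k_n}.$$
Integrate against $h(z)$ over the lines $\Im z=\pm1$. Do this first for finite sums in $\psi^L$, and then pass to the $L^2$ limit. Since $R$ exceeds the bandwidth of $h$, we may replace $\mathbf M$ by $\pm\frac i2I+\mathcal C\mathfrak r_s$. The result is
$$(Sh\phi)_n=\big(-\psi(k_n)+2E(k_n)\big)J\phi_n,\qquad E(k)=\int\frac{h(u)-h(k)}{u-k}\mathfrak r_s(u)\,du .$$

We have
$$|E|\le Ct\big(\langle\cdot\rangle^{-1}*v\iota|\mathfrak r_s|+v\iota\,(\langle\cdot\rangle^{-1}*|\mathfrak r_s|)\big).$$
By (8) and (9), $\|E^*/v\|_{\ell^4}=o(1)$. Also $\|p-\phi\|_{\ell^2}\le Ct$, so (4) and (8) control $Sh(p-\phi)$. Therefore
$$p=\phi+\psi J\phi+\varrho,\qquad\|[\varrho]/v\|_{\ell^4}\le Ct^2+o(1).\tag{10}$$

The bands of $h$ and of $h\psi=\frac12\Im(h+i\psi)^2$ avoid $[-L,L]$. Thus
$$\tau(h)\sim_L\tau':=-2(h+h\psi J)\mathfrak r_sJ-2\sum h_n\varrho_n\phi_n^TJ\delta_{k_n}.$$
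Put $n=-2h\mathfrak rJ$, which is traceless. We estimate the terms as follows.

* $\|n\|_{(1)}$ and $\|h\psi\mathfrak r_s\|_{(2)}$ are $o(1)$, since $\iota\mathfrak r$ and $\iota\mathfrak r_s$ tend to $0$ in $L^2$.
* $\|h(\mathfrak r_s-\mathfrak r)\|_{(2)}=o(1)$ by (9). For $|k|<T$ use $4(\frac1q-\frac23)>1$, and for $|k|\ge T$ use Cauchy–Schwarz.
* The last sum in $\tau'$ has $\|\cdot\|_{(2)}\le Ct^3+o(1)$, by (10) and $\|v^2\|_q\le C$.

With $e=\tau'+e_0+\tau'\star e_0$, we conclude that
$$\Psi_h\Psi^s\equiv_LI+\mathcal Ce,\qquad\|e\|_{(1)}+\|e-n\|_{(2)}\le Ct^3+o(1).\tag{11}$$

**Step 4: nondegeneracy.** We claim that, for small $t$ and large $s$, the potential $\Psi_h\cdot a_s$ satisfies (F) with $\gamma=ct$ and $T_0=\log T+1$.

The map $\xi\mapsto\xi^TJA\xi/|\xi|$ has Lipschitz constant at most $3|A|$. So by (10) we may replace the new eigenvectors by $e^{\psi J}\phi$, at a cost of $(Ct^2+o(1))w_j$. By symmetry take $j>0$.

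For $T_0\le j<T$, Lemma 9 gives
$$D(A(\cdot-j),e^{\psi J}\phi^b)\ge ct\,w_j .\tag{12}$$
Here we use level $L$ if $\ell\le L+\frac12$ and level $L+1$ otherwise. This works because $\mathcal T_L\subset\mathcal T_{L+1}$ and $\psi^{L+1}(j_L)=\psi^L(j_{L+1})=0$.

To pass from $\phi^b$ to $\phi$, consider any sequence $s\to\infty$ with corresponding $j$ and $A$. After passing to a subsequence, $A$ converges and one of three cases holds.

* **$j\ge T$.** By Lemma 5(b) and the computation (2), $\liminf D^2\ge c\int_0^\infty|A|^2$. This is bounded below on $\mathcal T_L$, by compactness and analyticity.
* **$T-j\to\infty$.** The indices with $|k_n|>T-1$ contribute $O((T-j)^{-9})$ to $D$. For the others use Lemma 5(a). The values of $D$ for $\phi$ and $\phi^b$ differ by $o(w_j)$, so (12) applies.
* **$T-j\to d\in[0,\infty)$.** By Lemmas 5(a) and 1(b), the parts of the two sums $D^2$ with $k_n<T$ differ by $o(1)$. The remaining part is at least $c\int_d^\infty|A|^2-o(1)$ for $\phi$, by Lemma 5(b). For $\phi^b$ it is at most $C\int_d^\infty|A|^2+o(1)$. So (12) again applies, with a smaller constant.

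This proves the claim.

**Step 5: correction.** By (11) and Step 4, the hypotheses of Proposition 8 hold for $\Psi_h\cdot a_s$ with $\eta=Ct$, once $t$ is small and $s$ is large.

On $[-L,L]$, the function $\hat n$ is a constant multiple of $\hat h*\hat{\mathbf N}^bJ$. This convolution uses $\hat{\mathbf N}^b$ only on a compact set away from $0$, where it belongs to $X'$. Moreover $\|\hat h\|_1\le Ct$.

Choose a continuous function $t(\ell)>0$ so small that the preceding steps apply and the $X'[-L,L]$ norm of $\hat n$ is at most $1/L$. If $X=C^\infty$, use the $C^L$ norm here. Then choose a continuous $\ell(s)\to\infty$ so slowly that all the estimates hold for $s\ge s_0$. The measures $e_s,n_s$ are continuous by their definitions, and $L(s)=\lfloor\ell(s)\rfloor$ is upper semicontinuous.

Proposition 8 now gives potentials $(\Psi_y\Psi_h\Psi^s)\cdot b\in\mathcal D$ with
$$(\Psi_y\Psi_h\Psi^s)^\circ\equiv_{L(s)}\mathcal C(n_s+n_s').$$
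The measure $n_s'$ is supported in $|k|\le\log T+3$ and has mass $O(T^{-4/3}\log T)$. So $\hat n_s'\to0$ in $C^\infty$. Lemma 2 gives the required continuity and the convergence to $b$.

To attach this path to the original one, multiply $h$ and $y$ by a cutoff that increases from $0$ to $1$ on $[s_0,s_0+1]$. Mixing is preserved, by Section 5. ∎

## 8. Proof of Theorem A

Apply Proposition 10 to the two given potentials $b_\pm$, and join the two paths at $a^0$. We obtain a locally uniformly mixing path $a_s\in\mathcal D$, $s\in\mathbb R$. On each compact interval it is $X'$-continuous for large $|s|$ and tends to $b_\pm$ as $s\to\pm\infty$. It remains to make it smooth everywhere.

**The smoothing step.** Let $L(s)$ be integer valued and upper semicontinuous. By (2), any locally uniformly mixing path satisfies (F) in the regime $T=0$, $q=2$, for suitable continuous $\gamma(s)$ and $T_0(s)$.

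Let $a_s^*$ be the mollification of $a_s$ at a continuous positive scale $\delta(s)$. It need not belong to $\mathcal D$. By Theorem K,
$$\Psi_{a_s^*\to a_s}\equiv_LI+\mathcal Ce_s,$$
where $e_s$ is continuous in $L^2$. By the choice of $\delta$, its norm can be made smaller than any prescribed positive continuous function of $s$.

Apply Proposition 8 with $n=0$, and then Lemma 2 with $b=a_s^*$. We obtain a new locally uniformly mixing path in $\mathcal D$. It is continuous in $C^\infty$ on $|x|<L(s)/2$, because $n_s'$ has compact support. On that region it is as close to $a_s^*$ as we wish. Its vectors $\phi_n$ are as close to the old ones as we wish.

**Iteration.** Apply this step for $m=1,2,\dots$, with $L(s)=2\lfloor|s|\rfloor+2m+4$. This gives paths $a_s^{(m)}$ that are smooth on $|x|<|s|+m+1$.

In the first step, choose the tolerances so that $a_s^{(1)}$ still converges to $b_\pm$ in $X'$ on compact intervals. For $m\ge2$ the previous path is already smooth on $|x|<|s|+m$, so mollification changes it arbitrarily little on $|x|\le|s|+m-1$. We can therefore require
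$$\|a_s^{(m)}-a_s^{(m-1)}\|_{C^{\lfloor|s|\rfloor+m}(|x|\le|s|+m-1)}\le\frac{2^{-m}}{\langle s\rangle},$$
$$|\phi_n^{(m)}-\phi_n^{(m-1)}|\le4^{-m}|\phi_n^{(m-1)}|\qquad(|n|\le m).$$

The limit $a_s^{(\infty)}$ is a continuous path in $C^\infty(\mathbb R)$. It lies in $\mathcal D$ by (C), and it tends to $b_\pm$ in $X'$ as $s\to\pm\infty$. Hence
$$V_s=\lambda_0+(a_s^{(\infty)})^2+(a_s^{(\infty)})',\qquad s\in[-\infty,\infty],$$
is the required path in $\mathcal M_X(\Lambda)$. ∎
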